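\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}

\begin{document}
\title[On the maximal order of $L(\sigma,\chi)$]{On the maximal order of $L(\sigma,\chi)$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For fixed $\sigma\in(1/2,1)$, the Riemann Hypothesis bounds $\log|L(\sigma,\chi)|$ by roughly the $(2-2\sigma)$-th power of the logarithm of the conductor, while probabilistic models predict the exponent $1-\sigma$. We determine the true maximal order for quadratic characters of $\F_q[T]$. For all but finitely many odd $q$ it is $n^{2-2\sigma}/(2\log_q n)$, constant included, where $n$ is the degree of the conductor, and we classify the characters which come close to this size. For every odd $q$ we show that the probabilistic prediction fails by a power for a large set of characters, and also for characters of prime conductor. The upper bound rests on a rigidity theorem: a character sum which nearly attains both Weil's bound and the trivial bound comes from a twist of one explicit curve.
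\end{abstract}

\maketitle

\section{Introduction and statement of results}

How large can an $L$-function be at a fixed point $\sigma\in(1/2,1)$? The known upper and lower bounds are far apart, even under the Generalized Riemann Hypothesis. Under this hypothesis, an argument going back to Littlewood gives
\begin{equation}\label{upper}
\log|L(\sigma,\chi)|\ll_\sigma \frac{(\log k)^{2-2\sigma}}{\log\log k}
\end{equation}
for non-principal Dirichlet characters modulo $k$. See \cite[Chapter XIV]{tit} and \cite{cc} for the case of the zeta function.

In the other direction, Montgomery \cite{mont} proved an $\Omega$-result for the zeta function with exponent $1-\sigma$, and conjectured that it gives the correct order. Lamzouri \cite{lam} supported this conjecture, and its analogues for Dirichlet $L$-functions, by a precise comparison with random Euler products. Using the resonance method, Aistleitner, Mahatab, Munsch and Peyrot \cite{ammp} showed that for large prime $k$ some non-principal character satisfies
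\begin{equation}\label{lower}
\log|L(\sigma,\chi)|\gg_\sigma \frac{(\log k)^{1-\sigma}}{(\log\log k)^{\sigma}},
\end{equation}
which is the predicted maximal order.

Over function fields the Riemann Hypothesis is a theorem of Weil, so the analogue of \eqref{upper} is unconditional; see \cite{cddir} for recent work on bounds of Littlewood's type in this setting. The method of \cite{ammp} was adapted to function fields in \cite{dlv}. Lumley \cite{lum} developed the probabilistic model for quadratic characters and obtained the analogue of \eqref{lower}, which is again the maximal order that the model predicts.\\

In this paper we find the true maximal order for these characters. Let $q$ be an odd prime power, and let $\HH_n$ be the set of monic square-free polynomials of degree $n\ge1$ in $\F_q[T]$. For $D\in\HH_n$ let $\chi_D=(\frac D\cdot)$. Write $\psi_Q$ for the quadratic character of $\F_Q$, and put
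$$
S_d(D)=\sum_{a\in\F_{q^d}}\psi_{q^d}(D(a)).
$$
The Euler product and Weil's theorem \cite[Theorem 5.41]{ln} give, for $\operatorname{Re}s>1/2$,
\begin{equation}\label{basic}
\log L(s,\chi_D)=\sum_{d\ge1}\frac{S_d(D)}{d\,q^{ds}},\qquad |S_d(D)|\le\min\big(q^d,\ nq^{d/2}\big).
\end{equation}
Throughout, $\log_q$ is the logarithm to base $q$, and
$$
W(n)=\frac{n^{2-2\sigma}}{2\log_q n}.
$$
The degree $n$ plays the role of $\log k$. Thus \eqref{upper} corresponds to the bound $\ll W(n)$, which follows from \eqref{basic}, and the probabilistic prediction is $n^{1-\sigma}(\log n)^{-\sigma}$.

To describe the extremal characters, let $Q=A^2$ be the square of an odd prime power. A \emph{circle} in $\PP^1(\F_Q)$ is an image of $\PP^1(\F_A)$ under $\mathrm{PGL}_2(\F_Q)$. The \emph{branch set} of a square-free polynomial consists of its roots, together with $\infty$ if the degree is odd. We call $D\in\HH_n$ \emph{Hermitian} if its branch set is a circle in $\PP^1(\F_Q)$ for some square $Q$ which is a power of $q$. Examples are $T^{q^h}\pm T$.

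\begin{thm}\label{th1}
Let $1/2<\sigma<1$. There are $q_0(\sigma)$ and $c(\sigma)>0$ such that for every odd prime power $q\ge q_0(\sigma)$,
$$
\limsup_{n\to\infty}\ \max_{D\in\HH_n}\frac{\log L(\sigma,\chi_D)}{W(n)}=1,\qquad
\liminf_{n\to\infty}\ \min_{D\in\HH_n}\frac{\log L(\sigma,\chi_D)}{W(n)}=-1.
$$
More precisely, for large $n$, and uniformly for $D\in\HH_n$ and real $t$,
\begin{align}
|\log L(\sigma+it,\chi_D)|&=(1+o(1))\,W(n)&&\text{if $D$ is Hermitian,}\label{herm}\\
|\log L(\sigma+it,\chi_D)|&\le(1-c(\sigma))\,W(n)&&\text{otherwise.}\label{nonherm}
\end{align}
\end{thm}

Formula \eqref{herm} holds for every odd $q$. So over function fields it is always \eqref{upper}, and not \eqref{lower}, that has the right order of magnitude. This half of the theorem is a short computation with classical maximal curves, and it may well have been noticed before. It is similar in spirit to Ulmer's result \cite{ulm} that the analytic bound for ranks of elliptic curves is sharp over function fields.

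The substance of Theorem \ref{th1} is the matching upper bound and the gap \eqref{nonherm}. Summing the bounds in \eqref{basic} loses a constant factor for every $q$, because they allow several of the $S_d(D)$ to be extremal at once. We rule this out by the following theorem, which is uniform in the characteristic.

\begin{thm}\label{th2}
There are absolute constants $\eta>0$ and $Q_0$ with the following property. Let $Q\ge Q_0$ be an odd prime power, and let $D\in\F_Q[x]$ be square-free and non-constant. If
$$
\deg D\le(1+\eta)\sqrt Q\qquad\text{and}\qquad\Big|\sum_{a\in\F_Q}\psi_Q(D(a))\Big|\ge(1-\eta)Q,
$$
then $Q$ is a square and the branch set of $D$ is a circle in $\PP^1(\F_Q)$.
\end{thm}

The closest earlier results that we know are of two kinds. The case of exact equality, that of maximal hyperelliptic curves of genus $(\sqrt Q-1)/2$, was treated by Garcia and Tafazolian \cite{gt}. For prime $Q$, improvements of Weil's bound in this range are due to Korobov \cite{kor} and Stark \cite{stark}, following Stepanov \cite{step}. Their method was recast geometrically by St\"ohr and Voloch \cite{sv}, whose theory we use to show that $Q$ is a square. The rest of our proof attaches to $D$ a polynomial in two variables and studies its irreducible factors.\\

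Hermitian polynomials are rare and have many small factors. The next two results show that the failure of the probabilistic prediction is not confined to them.

\begin{thm}\label{th3}
Let $q$ be odd, $1/2<\sigma<1$ and $0<\delta<1$. There is $c>0$ such that, for all sufficiently large $n$, at least $\exp(cn^\delta)$ monic square-free $D$ of degree at most $n$ satisfy
$$
\log L(\sigma,\chi_D)\ge c\,\frac{n^{(2-\delta)(1-\sigma)}}{\log n}.
$$
\end{thm}

\begin{thm}\label{th4}
Let $q$ be odd and $1/2<\sigma<1$. There is a sequence of monic irreducible polynomials $D$, of even degrees $n\to\infty$, for which
$$
\log L(\sigma,\chi_D)=(1+o(1))\frac{n^{2-2\sigma}}{(2\log_qn)^{3-2\sigma}}.
$$
\end{thm}

By quadratic reciprocity, the character in Theorem \ref{th4} is the Legendre symbol modulo $D$. Hence $2-2\sigma$ is also the true exponent for the family of all Dirichlet characters to prime moduli in $\F_q[T]$.\\

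Several problems remain open. The examples above use the Frobenius map, and they do not decide between \eqref{upper} and \eqref{lower} over the integers. For the finitely many $q<q_0(\sigma)$ we obtain the order of magnitude but not the constant, although we expect Theorem \ref{th1} to hold for them too. We determine the upper limit in $n$, not the maximum in each individual degree. Finally, our examples owe their size to the primes of a single degree, whose contribution is negligible at $\sigma=1$, so they do not bear on the maximal order of $L(1,\chi)$.

\section{Proof of Theorem \ref{th1}}\label{sec1}

In this section we assume Theorem \ref{th2}. Implied constants may depend on $q$ and $\sigma$.

We begin with an observation on circles. Let $Q=A^2$. If $a\in\F_Q\setminus\F_A$, then $b=a^A-a$ satisfies $b^{A-1}=-1$, so
\begin{equation}\label{sign}
\psi_Q(a^A-a)=(-1)^{(A+1)/2}.
\end{equation}
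Suppose that the branch set of $D\in\F_Q[x]$ is a circle, and is mapped to $\PP^1(\F_A)$ by $\theta\in\mathrm{PGL}_2(\F_Q)$. Then $D$ is a constant multiple of $\theta(x)^A-\theta(x)$ times the $(A+1)$-th power of the denominator of $\theta$. Since $A+1$ is even, $\psi_Q(D(a))$ is the same for all $a\in\F_Q$ off the circle. Moreover the curve $y^2=D(x)$ is isomorphic over $\F_Q$ to $y^2=c(x^A-x)$ for some $c$. So it has genus $g=(A-1)/2$ and $Q+1\pm(Q-A)$ points.\\

Let $D\in\HH_n$ be Hermitian, with $Q=A^2=q^{d_0}$. Then $n\in\{A,A+1\}$. Let $\omega_1,\dots,\omega_{2g}$ be the Frobenius eigenvalues of $y^2=D(x)$ over $\F_q$, and put $P_d=\sum_j\omega_j^d$. For $d\ge1$ we have
$$
|S_d(D)+P_d|\le1,\qquad |P_d|\le q^d+1,\qquad P_{-d}=q^{-d}P_d .
$$
The point count above gives $|P_{d_0}|=Q-A=2gA$. As $|\omega_j^{d_0}|=A$, the numbers $\omega_j^{d_0}$ are all equal to $A$ or all equal to $-A$. Hence $|P_d|=A|P_{d-d_0}|$, and so
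$$
S_d(D)\ll\min(q^d,A)\quad(d<d_0),\qquad S_d(D)\ll Aq^{d-d_0}\quad(d_0<d\le2d_0).
$$
Using \eqref{basic} for $d>2d_0$, we obtain for $s=\sigma+it$
$$
\log L(s,\chi_D)=\pm\frac{A^{2-2s}}{d_0}+O\big(A^{1-\sigma}+A^{3-4\sigma}\big),
$$
where the sign is that of $S_{d_0}(D)$. Both exponents in the error term are less than $2-2\sigma$, so this proves \eqref{herm}.

Both signs occur. Take $A=q^h$. The values of $T^A+T$ on $\F_Q$ lie in $\F_A$ and are therefore squares in $\F_Q$, which gives the sign $+$. By \eqref{sign}, $T^A-T$ gives the sign $-$ when $h$ is even.\\

Now suppose that $D$ is not Hermitian. Put $\lambda=2\log_qn$ and $\kappa=\min(1-\sigma,\sigma-1/2)$. By \eqref{basic},
$$
\frac{|S_d(D)|}{d\,q^{d\sigma}}\le\frac\lambda d\,q^{-\kappa|d-\lambda|}\,W(n).
$$
Let $d_0$ be an integer nearest to $\lambda$, and let $Q=q^{d_0}$. The terms with $|d-\lambda|>\sqrt\lambda$ add up to $o(W(n))$. Thus the terms with $d\ne d_0$ add up to at most
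$$
\Big(\frac{2q^{-\kappa/2}}{1-q^{-\kappa}}+o(1)\Big)W(n).
$$
For large $n$, one of the two inequalities in Theorem \ref{th2} must fail. If $n>(1+\eta)\sqrt Q$, then
$$
|S_{d_0}(D)|\,Q^{-\sigma}\le Q^{1-\sigma}\le(1+\eta)^{-(2-2\sigma)}n^{2-2\sigma}.
$$
If $|S_{d_0}(D)|<(1-\eta)Q$, then a weighted geometric mean with Weil's bound gives
$$
|S_{d_0}(D)|\,Q^{-\sigma}\le\big((1-\eta)Q\big)^{2\sigma-1}\big(n\sqrt Q\big)^{2-2\sigma}Q^{-\sigma}=(1-\eta)^{2\sigma-1}n^{2-2\sigma}.
$$
In either case
$$
|\log L(\sigma+it,\chi_D)|\le\Big((1+\eta)^{-2\kappa}+\frac{2q^{-\kappa/2}}{1-q^{-\kappa}}+o(1)\Big)W(n).
$$
This gives \eqref{nonherm} once $q$ is large in terms of $\sigma$, and Theorem \ref{th1} follows.

\section{Proof of Theorem \ref{th2}}

If the theorem is false, there is a sequence of counterexamples with $Q\to\infty$ and $\eta\to0$. The characteristic $p$ may vary. All asymptotic notation in this section refers to this sequence, and we discard finitely many of its terms whenever necessary. Put $A=\sqrt Q$. By Weil's bound, $\deg D\sim A$.

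Let $w$ be the even number among $\deg D$ and $\deg D+1$. Choose $a_0\in\F_Q$ at which $\psi_Q\circ D$ takes its most frequent value, and replace $D(x)$ by $D(a_0)^{-1}x^wD(a_0+1/x)$. This moves the branch set by an element of $\mathrm{PGL}_2(\F_Q)$. We may therefore assume that $D$ is monic, of even degree $w=2g+2\sim A$, and that
\begin{equation}\label{most}
\psi_Q(D(a))=1\quad\text{for all but $o(Q)$ elements $a\in\F_Q$.}
\end{equation}

\begin{lemma}\label{square}
$Q$ is a square.
\end{lemma}

\begin{proof}
We recall what we need from \cite[\S\S1--2]{sv}. Consider a base-point-free linear system of degree $e$ and projective dimension $r$ on a curve $X$ of genus $g$ over $\F_Q$. Let $j_0(P)<\dots<j_r(P)$ be the orders of vanishing of its sections at a point $P$, and let $\epsilon_0<\dots<\epsilon_r$ be these orders at a general point.
\begin{itemize}
\item[(a)] If $\epsilon$ is one of the $\epsilon_i$ and $p\nmid\binom\epsilon m$, then $m$ is one of the $\epsilon_i$.
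\item[(b)] There are a subsequence $\nu_0<\dots<\nu_{r-1}$ of the $\epsilon_i$ and an effective divisor of degree $(2g-2)\sum\nu_i+(Q+r)e$, whose multiplicity is at least $r$ at each point of $X(\F_Q)$ and at least $\sum_{i<r}(j_i(P)-\nu_i)$ at every point $P$.
\end{itemize}

Let $X$ be the curve $y^2=D(x)$. Then $Q\sim4g^2$, and $|X(\F_Q)|\sim8g^2$ by \eqref{most}. Put $t=1/100$ and $B=\lfloor(1+t)g\rfloor$. We use the complete linear system of $B$ times the polar divisor of $x$. It has the basis $x^i$ $(0\le i\le B)$, $x^iy$ $(0\le i<B-g)$, so $e=2B$ and $r=2B-g$. At each of the $w$ ramification points of $x$ the orders are $0,2,\dots,2B$ and $1,3,\dots,2(B-g)-1$.

Write $\sum\epsilon_i=\vartheta g^2$. In (b), use the second multiplicity bound at the ramification points and the first at the other rational points. After division by $g^3$ this gives
$$
2\vartheta+8(1+t)\ge8(1+2t)+2\big((1+t)^2+t^2-\vartheta\big)-o(1),
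$$
that is, $\vartheta\ge\frac12+3t+t^2-o(1)$.

The numbers $0,1,\dots,B$ are among the $\epsilon_i$. Let $\mathcal E$ be the set of the other $B-g$ of them. Their sum is at least $(2t+t^2/2-o(1))g^2$, so their mean exceeds $A$. None of them exceeds $2B<1.011A$. Therefore more than half of the elements of $\mathcal E$ lie in $I=[0.97A,1.011A]$.

Suppose that $Q=p^{2j+1}$. Put $\Lambda=\lceil\sqrt p/5\rceil p^j$ if $p\ge5$, and $\Lambda=3^{j-1}$ if $p=3$. In both cases $0.19A<\Lambda<0.45A$. Lucas's theorem shows that $p\nmid\binom\epsilon\Lambda$ for all integers $\epsilon\in I$. Indeed, for $p\ge5$ we have $\Lambda\le\epsilon<p^{j+1}$, and for $p=3$ we have $\lfloor\epsilon/3^{j-1}\rfloor=5$. Since $\epsilon-\Lambda>0.52A>B$, it follows from (a) that $\epsilon\mapsto\epsilon-\Lambda$ maps $\mathcal E\cap I$ injectively into $\mathcal E\setminus I$. This is a contradiction.
\end{proof}

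Thus $A$ is a power of $p$. Let $k$ be an algebraic closure of $\F_Q$, and put $M=(A+1)/2$. Let $D^*$ be obtained by raising the coefficients of $D$ to the $A$-th power, so that
$$
D(x)^A=D^*(x^A),\qquad D^*(z)^A=D(z^A).
$$
As $\alpha$ runs through the roots of $D$, both $\alpha^A$ and $\alpha^{1/A}$ run through the roots of $D^*$.

\begin{lemma}\label{aux}
There are non-zero $u,v,R\in k[x,z]$ such that
\begin{equation}\label{pell}
u^2-v^2D(x)D^*(z)=(x^A-z)(z^A-x)R .
\end{equation}
In each variable, $u$ has degree at most $A/2+o(A)$, and $v$ and $R$ have degree $o(A)$. For every root $\alpha$ of $D$,
\begin{equation}\label{contact}
(x-\alpha)^M\mid u(x,\alpha^A),\qquad (z-\alpha^{1/A})^M\mid u(\alpha,z).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{most} and linear algebra there is a non-zero $v$, of degree at most $s=o(A)$ in each variable, which vanishes at $(a,a^A)$ whenever $\psi_Q(D(a))=-1$. Put $N=w/2+s$.

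In $\PP^1\times\PP^1$ consider the curves $\Gamma:z=x^A$ and $\Gamma':x=z^A$. They meet transversally, at the points $(a,a^A)$ with $a\in\PP^1(\F_Q)$. The polynomials
$$
v(x,x^A)D(x)^M\qquad\text{and}\qquad v(z^A,z)D^*(z)^M
$$
have degree at most $N(A+1)$, so they are sections of $\mathcal O(N,N)$ on $\Gamma$ and $\Gamma'$ respectively. They agree at the finite intersection points, by the choice of $v$ and because
$$
D^*(a^A)^M=D(a)^{AM}=\psi_Q(D(a))D(a)^M .
$$
They also agree at $(\infty,\infty)$, where both values are the coefficient of $x^sz^s$ in $v$. Hence they define a section on $\Gamma\cup\Gamma'$. Since $H^1(\PP^1\times\PP^1,\mathcal O(m,m))=0$ for every integer $m$, and in particular for $m=N-A-1$, this section is the restriction of a polynomial $u$ of degree at most $N$ in each variable.

The left side of \eqref{pell} vanishes on $\Gamma$ and $\Gamma'$. This gives $R$, of degree at most $2N-A-1=o(A)$ in each variable. We have $u\ne0$ because $v(x,x^A)\neq 0$, and $R\ne0$ because $D(x)D^*(z)$ is not a square. Finally, $u(x,\alpha^A)$ is congruent to $u(x,x^A)=v(x,x^A)D(x)^M$ modulo $(x-\alpha)^A$. This proves the first part of \eqref{contact}, and the second part is symmetric.
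\end{proof}

By \eqref{contact}, the restriction of $u$ to each of about $2A$ lines is almost a pure power. The next lemma shows that this can happen in only two ways.

\begin{lemma}\label{dich}
After passing to a subsequence, one of the following holds.
\begin{itemize}
\item[(i)] There is $\gamma\in\mathrm{PGL}_2(k)$ such that $\alpha^A=\gamma(\alpha)=\alpha^{1/A}$ for all but $o(A)$ roots $\alpha$ of $D$.
\item[(ii)] We have $u=Cu_1$, where in each variable $C$ has degree $A/2+o(A)$ and $u_1$ has degree $o(A)$, and $C$ is irreducible.
\end{itemize}
\end{lemma}

\begin{proof}
For an irreducible factor $C$ of $u$, let $m_C$ be its multiplicity, and let $a_C$ and $b_C$ be its degrees in $x$ and $z$. If $a_C\ge1$, let $e_C(\alpha)\le a_C$ be the order of vanishing of $C(x,\alpha^A)$ at $x=\alpha$.

By \eqref{pell}, $u(x,\alpha^A)$ vanishes identically only if $R(x,\alpha^A)$ does, and this happens for $o(A)$ roots $\alpha$. For the other roots, \eqref{contact} gives $\sum_Cm_Ce_C(\alpha)\ge M$. Hence $u$ has degree $A/2+o(A)$ in $x$, and
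$$
\sum_{C:\,a_C\ge1}m_C\sum_\alpha\big(a_C-e_C(\alpha)\big)=o(A^2).
$$
Call $C$ \emph{$x$-good} if $a_C\ge1$ and $\sum_\alpha e_C(\alpha)\ge(1-\varepsilon)a_Cw$. If $\varepsilon\to0$ sufficiently slowly, the factors which are not $x$-good contribute $o(A)$ to the degree of $u$ in $x$. We define \emph{$z$-good} factors in the same way, using the points $(\alpha,\alpha^{1/A})$. Every assertion below has a counterpart with the variables exchanged.

Let $C$ be $x$-good. Write $C=C_0(x^P,z)$, with $P$ the largest possible power of $p$, and call $a'=a_C/P$ the separable degree of $C$ in $x$. The discriminant of $C_0$ with respect to its first variable is a non-zero polynomial in $z$ of degree at most $2(a'-1)b_C$. At $z=\alpha^A$ the polynomial $C_0$ has a root of multiplicity $e_C(\alpha)/P$, so the discriminant vanishes there to order at least $e_C(\alpha)/P-1$. Therefore $((1-\varepsilon)a'-1)w\le2(a'-1)b_C$, and so
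\begin{equation}\label{disc}
a'\ge2\quad\Longrightarrow\quad b_C\ge(1-2\varepsilon)w/2 .
\end{equation}

Suppose that some $x$-good factor $C$ has $a'\ge2$. By \eqref{disc}, $b_C\sim A/2$, so $m_C=1$ and $C$ is $z$-good. As $p$ is odd, $b_C$ is not a power of $p$. Hence the separable degree of $C$ in $z$ is at least $2$, and the counterpart of \eqref{disc} gives $a_C\sim A/2$. This is case (ii).

We may now assume that all $x$-good factors have separable degree $1$ in $x$, and likewise for $z$. An $x$-good factor then has the form $C=F(z)x^P+G(z)$, with $P=a_C<A$. It vanishes at $(\alpha,\alpha^A)$ for at least $(1-\varepsilon)w$ roots $\alpha$. For each of them, $\alpha^P$ is a root of the non-zero polynomial $F(Y^{A/P})Y+G(Y^{A/P})$, of degree at most $b_CA/P+1$. Thus $b_C\ge(1-o(1))a_C$, uniformly in $C$.

It follows that the $x$-good factors contribute $A/2+o(A)$ to the degree of $u$ in $z$. So one of them, say $C$, is also $z$-good. For this factor $a_C\sim b_C$, both degrees are powers of $p$, and $C$ is a polynomial in $x^{a_C}$ and $z^{b_C}$. Since $C$ is not a $p$-th power, $a_C=b_C=1$. Then $C=0$ is the graph of some $\gamma\in\mathrm{PGL}_2(k)$, and (i) holds.
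\end{proof}

\begin{lemma}\label{conic}
Case \textup{(ii)} of Lemma \ref{dich} does not occur.
\end{lemma}

\begin{proof}
Suppose that it does. The two partial derivatives of $C$ are not both zero, and by the symmetry of \eqref{pell} we may assume that $\partial C/\partial z\ne0$. Put $K=k(z)$. Call an element of $K(x)$ \emph{small} if its numerator and denominator have degree $o(A)$ in $x$. Smallness is preserved by a bounded number of field operations, and by taking Taylor coefficients of bounded order in $z$. The polynomial $C$ is prime in $K[x]$, and non-zero small elements have valuation $0$ at $C$.

The elements $\rho=(z^A-x)R$ and $\mu=v^2D^*(z)/\rho$ are small, and \eqref{pell} reads
$$
u^2=\rho\,\big(x^A-z+\mu D(x)\big).
$$
Define $\mu_i$ and $c_i$ by the expansions in $K(x)[[h]]$
$$
\mu(x,z+h)=\sum_i\mu_ih^i,\qquad u(x,z+h)\Big(\frac{\rho(x,z+h)}{\rho(x,z)}\Big)^{-1/2}=\sum_ic_ih^i,
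$$
where the square root has constant term $1$. Each of $c_0,\dots,c_3$ is a polynomial of degree at most $A/2+o(A)$ in $x$, divided by one of degree $o(A)$. At $C$, the element $c_0=u$ has valuation $1$. The element $c_1$ is congruent to $u_1\,\partial C/\partial z$ modulo $C$, so it has valuation $0$. Squaring the second expansion gives
\begin{equation}\label{four}
\begin{aligned}
c_0^2&=\rho\,(x^A-z+\mu D),&\qquad 2c_0c_1&=\rho\,(\mu_1D-1),\\
2c_0c_2+c_1^2&=\rho\mu_2D,& 2c_0c_3+2c_1c_2&=\rho\mu_3D .
\end{aligned}
\end{equation}
The third equation shows that $\mu_2\ne0$. Eliminating $D$ from the last two, we get
$$
c_1(\mu_3c_1-2\mu_2c_2)=2c_0(\mu_2c_3-\mu_3c_2).
$$
So $C$ divides the numerator of $\mu_3c_1-2\mu_2c_2$. Comparing degrees, we find a small $\tau$ with
\begin{equation}\label{ode}
\mu_3c_1-2\mu_2c_2=\tau c_0 .
\end{equation}

Consider the following linear forms in $\xi_0,\xi_1,\xi_2$:
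$$
Y_0=\rho(-z\xi_0+\xi_1+\mu\xi_2),\quad Y_1=\frac\rho2(\mu_1\xi_2-\xi_0),\quad Y_2=\rho\mu_2\xi_2-\frac{\mu_3Y_1-\tau Y_0}{\mu_2}.
$$
They are linearly independent and have small coefficients. By \eqref{four} and \eqref{ode}, their values at the point $\Xi=(1,x^A,D(x))$ are $c_0^2$, $c_0c_1$ and $c_1^2$. Thus the non-degenerate quadratic form $\mathcal G=Y_1^2-Y_0Y_2$ vanishes at $\Xi$.

Every quadratic form with small coefficients which vanishes at $\Xi$ is a multiple of $\mathcal G$. Indeed, after subtracting a multiple of $\mathcal G$, it is a combination of $Y_0^2$, $Y_0Y_1$, $Y_0Y_2$, $Y_1Y_2$, $Y_2^2$ with small coefficients. The values of these monomials at $\Xi$ have the distinct valuations $4,3,2,1,0$ at $C$, so all five coefficients are zero.

Now we use that $\Xi$ does not depend on $z$. Clear the denominators of $\mathcal G$ and specialise $z$ to a general element of $k$. This gives a non-zero form $\mathcal G_0$, with small coefficients in $k[x]$, which vanishes at $\Xi$ and is therefore proportional to $\mathcal G$. So the conic $\mathcal G=0$ is defined over $k(x)$. Its dual conic is then given by a non-degenerate form $\mathcal G^\vee$ with coefficients in $k[x]$. The line $Y_0=0$ is tangent to $\mathcal G=0$, whence
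$$
\mathcal G^\vee\big(-z\rho,\ \rho,\ v^2D^*(z)\big)=0
$$
in $k[x,z]$. Substitute for $z$ a root $\beta$ of $D^*$ with $R(x,\beta)\ne0$. We obtain $\mathcal G^\vee(-\beta,1,0)=0$ for $w-o(A)$ distinct values of $\beta$. This is impossible, since a non-degenerate conic does not contain three collinear points.
\end{proof}

We are left with case (i). The roots described there lie in $\F_Q$. Choose $\theta\in\mathrm{PGL}_2(\F_Q)$ mapping three of them to $0,1,\infty$, and let $\theta^*$ be obtained by raising the coefficients of $\theta$ to the $A$-th power. Each of these roots satisfies $\theta(\alpha)^A=\theta^*(\gamma(\alpha))$. Thus $\theta^*\circ\gamma$ and $\theta$ agree at three points, so they are equal, and $\theta(\alpha)^A=\theta(\alpha)$. In other words, all but $o(A)$ roots of $D$ lie on the circle $\theta^{-1}(\PP^1(\F_A))$.

Let $D_0$ be the monic square-free polynomial with this circle as its branch set, and let $E$ be the square-free part of $DD_0$. The circle has $A+1$ points and $w\sim A$, so $\deg E=o(A)$. By \eqref{most} and the observation at the start of Section \ref{sec1},
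$$
\Big|\sum_{a\in\F_Q}\psi_Q(E(a))\Big|=(1+o(1))Q .
$$
Weil's bound now forces $E=1$. Hence $D=D_0$, contrary to our assumption that $D$ is a counterexample. The proof of Theorem \ref{th2} is complete.

\section{Proof of Theorem \ref{th3}}

Let $A=q^h$ be the least power of $q$ with $A\ge n^{1-\delta/2}$, and put $m=\lfloor n/(2A)\rfloor$. Then $m\asymp n^{\delta/2}$ and $m=o(A)$. Fix a monic irreducible $P\in\F_q[x]$ of degree $m$. Let $\mathcal F$ be the set of polynomials
$$
\phi(x,z)=P(x)+P(z)-P(0)+xz\,\phi_0(x,z),
$$
where $\phi_0\in\F_q[x,z]$ is symmetric and of degree at most $m-2$ in each variable. Then $|\mathcal F|=q^{m(m-1)/2}$. Each $\phi$ is monic in $x$ and satisfies $\phi(x,0)=P(x)$, so it is irreducible and separable in $x$. The polynomial $f_\phi(x)=\phi(x,x^A)$ is monic of degree $mA$.

We claim that $f=f_\phi f_{\phi'}$ is not a square if $\phi\ne\phi'$. Put $\Phi=\phi\phi'$. Then $\Phi$ and $\partial\Phi/\partial x$ are coprime, and their resultant with respect to $z$ is a non-zero polynomial in $x$ of degree at most $8m^2$. Substituting $z=x^A$ turns these two polynomials into $f$ and $df/dx$, so the greatest common divisor of the latter divides the resultant. If $f$ were a square, this common divisor would have degree at least $mA>8m^2$. This proves the claim.

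For $\phi\ne\phi'$, let $D_{\phi,\phi'}$ be the square-free part of $f_\phi f_{\phi'}$. It has degree at most $n$. By the claim it is non-constant, and for fixed $\phi$ it determines $\phi'$. Put $Y=\lceil(\sigma-1/2)^{-1}\log_qn\rceil$, and for all pairs $\phi,\phi'$ let
$$
\Sigma(\phi,\phi')=\sum_{d\le Y}\frac{S_d(f_\phi f_{\phi'})}{d\,q^{d\sigma}} .
$$
Passing to the square-free part changes $S_d$ by at most $\min(q^d,n)$. Hence \eqref{basic} gives
\begin{equation}\label{trunc}
\log L(\sigma,\chi_{D_{\phi,\phi'}})=\Sigma(\phi,\phi')+O(n^{1-\sigma})\qquad(\phi\ne\phi').
\end{equation}

For every $d$ we have
$$
\sum_{\phi,\phi'\in\mathcal F}S_d(f_\phi f_{\phi'})=\sum_{a\in\F_{q^d}}\Big(\sum_{\phi\in\mathcal F}\psi_{q^d}(f_\phi(a))\Big)^2\ge0 .
$$
Since $\phi$ is symmetric, $f_\phi$ maps $\F_{A^2}$ into $\F_A$. Hence $S_{2h}(f_\phi f_{\phi'})\ge A^2-n$ for all pairs. As $2h\le Y$, the mean of $\Sigma(\phi,\phi')$ over all pairs is at least
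$$
V=\frac{A^2-n}{2hA^{2\sigma}}\gg\frac{n^{(2-\delta)(1-\sigma)}}{\log n}.
$$
Trivially $|\Sigma(\phi,\phi')|\le n^B$ for a constant $B$. So $\Sigma(\phi,\phi')\ge V/2$ for a proportion at least $n^{-B}$ of the pairs. For some $\phi$, this inequality therefore holds for at least $|\mathcal F|n^{-B}-1\ge\exp(cn^\delta)$ choices of $\phi'\neq\phi$. These give distinct polynomials $D_{\phi,\phi'}$, and the error term in \eqref{trunc} is $o(V)$. Theorem \ref{th3} follows.

\section{Proof of Theorem \ref{th4}}

Let $A=q^h$, let $c$ generate the multiplicative group of $\F_{A^2}$, and let $P\in\F_q[T]$ be its minimal polynomial, of degree $2h$. We take
$$
D(T)=P(T^{A+1}),\qquad n=2h(A+1).
$$
If $c$ is a primitive element of $\F_Q$ and $Q\equiv1\pmod4$, then $T^m-c$ is irreducible over $\F_Q$ whenever $m\mid Q-1$ \cite[Theorem 3.75]{ln}. Thus a root of $T^{A+1}-c$ has degree $n$ over $\F_q$, and $D$ is irreducible.

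For $a\in\F_{A^2}$ we have $a^{A+1}\in\F_A$, so $D(a)$ is a non-zero element of $\F_A$. Hence $S_{2h}(D)=A^2$. By \eqref{basic}, the larger multiples $d$ of $2h$ contribute $O(hA^{3-4\sigma})$ to $\log L(\sigma,\chi_D)$.

Suppose that $2h\nmid d$, and put $r=\gcd(A+1,q^d-1)$. Then $r$ divides $q^e-1$, where $e=\gcd(2h,d)$. Either $e=h$ and $r=2$, or $e\le2h/3$. In both cases $r\le A^{2/3}$. The maps $a\mapsto a^{A+1}$ and $a\mapsto a^r$ take each value in $\F_{q^d}$ equally often. Therefore
$$
|S_d(D)|=|S_d(P(T^r))|\le\min\big(q^d,\ 2hA^{2/3}q^{d/2}\big).
$$
Summing over $d$, we obtain
$$
\log L(\sigma,\chi_D)=\frac{A^{2-2\sigma}}{2h}+O\big(hA^{3-4\sigma}+(hA^{2/3})^{2-2\sigma}\big).
$$
As $h\to\infty$ we have $2h\sim2\log_qn$ and $A\sim n/(2\log_qn)$, which gives Theorem \ref{th4}.

\begin{thebibliography}{99}

\bibitem{ammp} C. Aistleitner, K. Mahatab, M. Munsch and A. Peyrot, \emph{On large values of $L(\sigma,\chi)$}, Q. J. Math. \textbf{70} (2019), 831--848.

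\bibitem{cc} E. Carneiro and V. Chandee, \emph{Bounding $\zeta(s)$ in the critical strip}, J. Number Theory \textbf{131} (2011), 363--384.

\bibitem{cddir} E. Carneiro, P. Darbar, M. K. Das, T. Ismoilov and A. P. Ramos, \emph{Littlewood's estimates for $L$-functions in the hyperelliptic ensemble}, arXiv:2509.21019.

\bibitem{dlv} D. \DJ oki\'c, N. Lelas and I. Vre\'cica, \emph{Large values of Dirichlet $L$-functions over function fields}, Int. J. Number Theory \textbf{16} (2020), 1081--1109.

\bibitem{gt} A. Garcia and S. Tafazolian, \emph{Certain maximal curves and Cartier operators}, Acta Arith. \textbf{135} (2008), 199--218.

\bibitem{kor} N. M. Korobov, \emph{An estimate of the sum of the Legendre symbols}, Dokl. Akad. Nauk SSSR \textbf{196} (1971), 764--767.

\bibitem{lam} Y. Lamzouri, \emph{On the distribution of extreme values of zeta and $L$-functions in the strip $1/2<\sigma<1$}, Int. Math. Res. Not. (2011), 5449--5503.

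\bibitem{ln} R. Lidl and H. Niederreiter, \emph{Finite fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{lum} A. Lumley, \emph{Moments and distribution of values for $L$-functions over function fields inside the critical strip}, Acta Arith. \textbf{201} (2021), 329--369.

\bibitem{mont} H. L. Montgomery, \emph{Extreme values of the Riemann zeta function}, Comment. Math. Helv. \textbf{52} (1977), 511--518.

\bibitem{stark} H. M. Stark, \emph{On the Riemann hypothesis in hyperelliptic function fields}, Proc. Sympos. Pure Math. \textbf{24} (1973), 285--302.

\bibitem{step} S. A. Stepanov, \emph{The number of points of a hyperelliptic curve over a finite prime field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969), 1171--1181.

\bibitem{sv} K.-O. St\"ohr and J. F. Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. (3) \textbf{52} (1986), 1--19.

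\bibitem{tit} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\bibitem{ulm} D. Ulmer, \emph{Elliptic curves with large rank over function fields}, Ann. of Math. (2) \textbf{155} (2002), 295--315.

\end{thebibliography}

\end{document}
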